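\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The critical dimension for Hamiltonian systems]{The critical dimension for extremal solutions of second and higher order Hamiltonian elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the system
\begin{equation*}
(-\Delta)^{m}u=\lambda f(v),\qquad (-\Delta)^{m}v=\lambda g(u)\qquad\text{in }\Omega\subset\mathbb{R}^{n}
\end{equation*}
with Navier boundary conditions, where $m\geq1$ and $f,g$ are arbitrary positive, nondecreasing, convex and superlinear functions. We prove that the extremal solution is bounded in every smooth bounded domain if $n\leq2m+2$ (Theorem \ref{Thm1}), and that it can be unbounded in a ball whenever $n\geq2m+3$ (Theorem \ref{Thm2}). This settles the analogue for such systems of the question of Brezis and V\'azquez. For $m=1$, regularity holds exactly up to dimension $4$, whereas for a single equation it holds up to dimension $9$. In convex domains we extend the positive result to cooperative systems with any number of equations (Theorem \ref{Thm3}).
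\end{abstract}
\maketitle
{\small {\bf Keywords:} Hamiltonian systems, extremal solutions, critical dimension, critical order, super poly-harmonic properties, a priori estimates.}

\section{Introduction}

We study the extremal solution of the Navier problem
\begin{equation}\label{PDE}
\begin{cases}
(-\Delta)^{m}u=\lambda f(v),\quad (-\Delta)^{m}v=\lambda g(u) & \text{in }\Omega,\\
\Delta^{k}u=\Delta^{k}v=0,\quad 0\leq k\leq m-1, & \text{on }\partial\Omega,
\end{cases}
\end{equation}
where $m\geq1$, $n\geq2$, $\Omega\subset\mathbb{R}^{n}$ is a smooth bounded domain, and
\begin{equation}\label{H}
\begin{gathered}
f,g\in C^{\infty}([0,\infty))\ \text{are positive, nondecreasing and convex},\\
f(s)/s\to\infty\quad\text{and}\quad g(s)/s\to\infty\quad\text{as }s\to\infty.
\end{gathered}
\end{equation}

There is a $\lambda^{*}\in(0,\infty)$ such that \eqref{PDE} has a minimal positive classical solution $(u_{\lambda},v_{\lambda})$ for $0<\lambda<\lambda^{*}$, and no positive classical solution for $\lambda>\lambda^{*}$. The increasing limit $(u^{*},v^{*})$ of the minimal solutions as $\lambda\uparrow\lambda^{*}$ is called the \emph{extremal solution}. For $m=1$ this theory is due to Montenegro \cite{Mo}, who uses two parameters $(\lambda,\sigma\lambda)$; replacing $g$ by $\sigma g$ gives \eqref{PDE}. The basic question is in which dimensions $(u^{*},v^{*})$ is bounded for all $f$, $g$ and $\Omega$.
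\medskip

{\em (i) Single equations}
\smallskip

For $-\Delta u=\lambda f(u)$, this question was raised by Brezis and V\'azquez \cite{BV}. The extremal solution for $f(u)=e^{u}$ is unbounded in a ball when $n\geq10$ \cite{JL}. Boundedness for general $f$ was proved by Nedev \cite{N} for $n\leq3$, by Cabr\'e \cite{C} for $n=4$ in convex domains, and by Villegas \cite{V2} for $n=4$ in all domains. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} reached the optimal range $n\leq9$. See \cite{C2} for a survey and \cite{X} for recent work on the fractional Laplacian.

For $\Delta^{2}u=\lambda f(u)$ with Navier conditions, Cowan, Esposito and Ghoussoub \cite{CEG} obtained boundedness for general $f$ when $n\leq5$. For $f(u)=e^{u}$, Dupaigne, Ghergu, Goubet and Warnault \cite{DGGW} obtained it when $n\leq12$.
\medskip

{\em (ii) Second order systems}
\smallskip

{\em (a) Special nonlinearities.} For $m=1$ and $f,g$ multiples of the exponential, Dupaigne, Farina and Sirakov \cite{DFS} proved boundedness for $n\leq9$, improving on Cowan \cite{Co1}. Power nonlinearities were treated in \cite{Co2,Ha}.
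\smallskip

{\em (b) General nonlinearities.} The closest result to ours is that of Aghajani and Cowan \cite{AC}. They assume that $g$ is a multiple of $f$ and that
\begin{equation*}
0<\liminf_{s\to\infty}\frac{ff''}{(f')^{2}}\leq\limsup_{s\to\infty}\frac{ff''}{(f')^{2}}\leq2 .
\end{equation*}
They prove boundedness for $n\leq4$, and for $n\leq9$ if the two limits coincide. Cowan and Fazly \cite{CF} studied systems with nonlinearities of product type. In the gradient case they obtained $n\leq3$ in convex domains and $n\leq9$ in balls.
\smallskip

These results suggest that the answer for \eqref{PDE} with $m=1$ should again be $n\leq9$. To our knowledge, the question has remained open for general $f$ and $g$. We answer it for every $m$, and the answer is not the expected one.

\begin{thm}\label{Thm1}
Assume \eqref{H} and $n\leq2m+2$. Then in every smooth bounded domain the extremal solution of \eqref{PDE} is bounded, and hence smooth.
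\end{thm}

\begin{thm}\label{Thm2}
Assume $n\geq2m+3$ and $\Omega=B_{1}$. Then there exist $f,g$ satisfying \eqref{H}, with $f',g'>0$, such that both $u^{*}$ and $v^{*}$ are unbounded.
\end{thm}

\begin{rem}
If $f=g$, then $u_{\lambda}=v_{\lambda}$, so Theorem \ref{Thm1} contains the boundedness results of \cite{N,V2}. The singularity in Theorem \ref{Thm2} is specific to systems. The derivatives $f'(v)$ and $g'(u)$ grow in turn as $|x|\to0$, on alternating ranges of scales.
\end{rem}

We also consider cooperative systems without variational structure,
\begin{equation}\label{GPDE}
\begin{cases}
(-\Delta)^{m_{i}}u_{i}=\lambda f_{i}(u_{1},\dots,u_{N}) & \text{in }\Omega,\\
\Delta^{k}u_{i}=0,\quad 0\leq k\leq m_{i}-1, & \text{on }\partial\Omega,
\end{cases}
\qquad 1\leq i\leq N.
\end{equation}
Here $m_{i}\geq1$, $f_{i}\in C^{\infty}([0,\infty)^{N})$ and, with indices taken modulo $N$,
\begin{equation}\label{GH}
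f_{i}>0,\qquad \partial_{j}f_{i}\geq0,\qquad \partial_{i+1}f_{i}>0,\qquad \lim_{|s|\to\infty}\frac{1}{|s|}\sum_{i}f_{i}(s)=\infty .
\end{equation}
The parameter $\lambda^{*}$ and the extremal solution $(u_{1}^{*},\dots,u_{N}^{*})$ are defined as before.

\begin{thm}\label{Thm3}
Assume \eqref{GH}, and let $\Omega$ be smooth, bounded and convex. Then $u_{i}^{*}$ is bounded in each of the following cases:
\begin{equation*}
\text{i)}\ \ n\leq2m_{i}+1;\qquad\qquad \text{ii)}\ \ n\leq2m_{i}+2\ \text{ and }f_{1},\dots,f_{N}\text{ are convex}.
\end{equation*}
\end{thm}

\begin{rem}
The range in ii) is optimal by Theorem \ref{Thm2}. We do not know whether the convexity of the $f_{j}$ is needed when $n=2m_{i}+2$, or whether Theorem \ref{Thm3} holds in non-convex domains.
\end{rem}

Our approach shares some features with the work of Chen, Dai and Qin \cite{CDQ} on Hardy-H\'enon equations of critical order. They regard a higher order equation as a chain of superharmonic functions and estimate the solution by iterated Green potentials. The iteration diverges logarithmically exactly when the order equals the dimension.

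We lengthen this chain by one step. Let $G=(-\Delta)^{-1}$. By convexity,
\begin{equation*}
u\leq C+G^{m+1}\big(\lambda f'(v)(-\Delta v)\big),
\end{equation*}
and we show that stability bounds the density on the right in $L^{1}(\Omega)$. Thus \eqref{PDE} behaves like a problem of order $2m+2$ with integrable data. If this order is super-critical, that is $n<2m+2$, then $u$ is bounded. At the critical order $n=2m+2$, we remove the logarithm by applying the superharmonicity of the chain on each superlevel set of $v$ (Lemma \ref{level}). If the order is sub-critical, the Hardy inequality for $(-\Delta)^{m+1}$ leaves room for a stable singular solution.

Several other ideas are borrowed. Testing stability with the Laplacian of the solution goes back to \cite{N,CEG}, and Lemma \ref{stab} is a variant of the stability inequalities in \cite{CG,DFS}. Villegas \cite{V1} built nonlinearities from prescribed radial data. The identification of a stable singular solution with the extremal one follows \cite{BV}. The use of second derivatives as subsolutions for convex nonlinearities is in the spirit of \cite{CLZ}.

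Sections 2 and 3 contain the proofs of Theorems \ref{Thm1} and \ref{Thm2}. In Section 4 we prove Theorem \ref{Thm3}, starting from a boundary layer estimate as in \cite{CDQ,FLN}.

\section{Proof of Theorem \ref{Thm1}}

Let $G$ be the Green operator of $-\Delta$ in $\Omega$ with zero boundary values. We write $G^{k}(x,y)$ for the kernel of its $k$-th power, and $G^{0}$ for the identity. Let $d(x)=\operatorname{dist}(x,\partial\Omega)$. Let $\varphi>0$ be the first Dirichlet eigenfunction, with $\max\varphi=1$ and eigenvalue $\mu_{1}$. Integrals are over $\Omega$ unless stated otherwise.

We use the following classical estimates \cite{CZ,Z}:
\begin{equation}\label{G1}
G1\leq C\varphi,\qquad G(x,y)\geq c\,\varphi(x)\varphi(y),\qquad G^{2}(x,y)\leq C\,G(x,y),
\end{equation}
and, for $n\geq3$,
\begin{equation}\label{G2}
C^{-1}G(x,y)\leq|x-y|^{2-n}\min\Big\{1,\frac{d(x)d(y)}{|x-y|^{2}}\Big\}\leq C\,G(x,y).
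\end{equation}
Composing kernels gives
\begin{equation}\label{G3}
G^{k}(x,y)\leq
\begin{cases}
C|x-y|^{2k-n} & \text{if }2k<n,\\
C\big(1+\big|\ln|x-y|\big|\big) & \text{if }2k=n,\\
C & \text{if }2k>n.
\end{cases}
\end{equation}

Problem \eqref{PDE} is equivalent to $u=\lambda G^{m}f(v)$, $v=\lambda G^{m}g(u)$. A \emph{supersolution} is a nonnegative pair satisfying these relations with $\geq$ in place of $=$. If there is one, the iteration started from $(0,0)$ increases to the minimal solution, which lies below every supersolution. Constants are supersolutions for small $\lambda$, so $\lambda^{*}>0$. Testing with $\varphi$ gives
\begin{equation}\label{eig}
\mu_{1}^{m}\int(u+v)\varphi=\lambda\int\big(f(v)+g(u)\big)\varphi .
\end{equation}
Since $f(s),g(s)\geq cs$, this shows that $\lambda^{*}<\infty$.

From now on $\lambda^{*}/2\leq\lambda<\lambda^{*}$ and $(u,v)=(u_{\lambda},v_{\lambda})$, which is smooth on $\overline{\Omega}$. Constants do not depend on $\lambda$. Put
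\begin{gather*}
F=\lambda f(v),\qquad P=\lambda f'(v),\qquad D_{v}=\lambda f''(v)|\nabla v|^{2},\qquad a=-\Delta v,\\
H=\lambda g(u),\qquad Q=\lambda g'(u),\qquad D_{u}=\lambda g''(u)|\nabla u|^{2},\qquad b=-\Delta u,
\end{gather*}
and $F_{0}=\lambda f(0)$, $H_{0}=\lambda g(0)$. All of these are nonnegative, because of the super poly-harmonic properties
\begin{equation*}
(-\Delta)^{k}u=G^{m-k}F>0,\qquad(-\Delta)^{k}v=G^{m-k}H>0,\qquad 0\leq k\leq m.
\end{equation*}
By \eqref{eig} and superlinearity,
\begin{equation}\label{L1}
\int(F+H+a+b)\varphi\leq C .
\end{equation}

\begin{lem}\label{stab}
For all bounded nonnegative functions $\xi$ and $\eta$,
\begin{equation*}
2\int P\xi\;G^{m}(Q\eta)\leq\int P\xi^{2}+\int Q\eta^{2}.
\end{equation*}
\end{lem}
\begin{proof}
Take $\lambda<\lambda'<\lambda^{*}$, and let $\phi=u_{\lambda'}-u$ and $\psi=v_{\lambda'}-v$. These functions are positive in $\Omega$. By convexity, $\phi\geq G^{m}(P\psi)$ and $\psi\geq G^{m}(Q\phi)$. Multiply the inequality
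\begin{equation*}
2\xi(x)\eta(y)\leq\xi(x)^{2}\frac{\phi(y)}{\psi(x)}+\eta(y)^{2}\frac{\psi(x)}{\phi(y)}
\end{equation*}
by $P(x)G^{m}(x,y)Q(y)$ and integrate in $x$ and $y$.
\end{proof}

The next estimate holds in every dimension.

\begin{lem}\label{mass}
We have
\begin{equation*}
\int(Pa+Qb)+\int\big(Pa\;G^{m}D_{u}+Qb\;G^{m}D_{v}\big)\leq C .
\end{equation*}
\end{lem}
\begin{proof}
Let $\mathcal{M}=\int(Pa+Qb)$ and $\mathcal{N}=\int(vD_{v}+uD_{u})$. Both are finite.

\textbf{\emph{Step 1.}} Since $-\Delta F=Pa-D_{v}$ and $-\Delta H=Qb-D_{u}$, we have
\begin{equation}\label{FH}
F=F_{0}+G(Pa)-GD_{v},\qquad H=H_{0}+G(Qb)-GD_{u}.
\end{equation}
Apply $G^{m-1}$, and write $\rho=G^{m-1}1\leq C$. This gives
\begin{equation}\label{ab}
b=F_{0}\rho+G^{m}(Pa)-G^{m}D_{v},\qquad a=H_{0}\rho+G^{m}(Qb)-G^{m}D_{u}.
\end{equation}
Multiply the first identity by $Qb$ and the second by $Pa$, integrate and add. By the symmetry of $G^{m}$ and Lemma \ref{stab} with $(\xi,\eta)=(a,b)$,
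\begin{equation}\label{defect}
\int\big(Pa\;G^{m}D_{u}+Qb\;G^{m}D_{v}\big)\leq F_{0}\int Qb\rho+H_{0}\int Pa\rho\leq C\mathcal{M}.
\end{equation}
It remains to bound $\mathcal{M}$.

\textbf{\emph{Step 2.}} We show that $\mathcal{N}\leq C\mathcal{M}$. Testing $-\Delta v=a$ with $\lambda(f'(v)-f'(0))$, and arguing likewise for $u$, we get
\begin{equation}\label{PaD}
\int Pa=\int D_{v}+\lambda f'(0)\int a,\qquad \int Qb=\int D_{u}+\lambda g'(0)\int b .
\end{equation}
In particular $\int D_{v}\leq\mathcal{M}$. By \eqref{ab} and the last inequality in \eqref{G1},
\begin{equation*}
v=Ga\leq C+G^{m+1}(Qb)\leq C+C\,G^{m}(Qb).
\end{equation*}
Hence, by \eqref{defect},
\begin{equation*}
\int vD_{v}\leq C\int D_{v}+C\int Qb\;G^{m}D_{v}\leq C\mathcal{M}.
\end{equation*}
The term $\int uD_{u}$ is handled in the same way.

\textbf{\emph{Step 3.}} We show that $\mathcal{M}\leq C\int(a+b)$. For $L>0$ we have
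\begin{equation*}
\int_{\{v<L\}}|\nabla v|^{2}=\int a\min\{v,L\}\leq L\int a .
\end{equation*}
Since $f''$ is bounded on $[0,L]$, it follows that $\int D_{v}\leq\mathcal{N}/L+C_{L}\int a$. The same holds for $D_{u}$, with $b$ in place of $a$.Insert these bounds in \eqref{PaD}, use Step 2, and fix $L$ large. The claim follows.

\textbf{\emph{Step 4.}} The operator $G$ is bounded on $L^{1}(\Omega)$. By \eqref{FH} and \eqref{G1},
\begin{equation*}
\int b\leq C\int F\leq C+C\int Pa\;G1\leq C+C\int Pa\,\varphi .
\end{equation*}
By \eqref{FH} and \eqref{L1},
\begin{equation*}
\int Pa\,\varphi=\int D_{v}\varphi+\mu_{1}\int(F-F_{0})\varphi\leq\int D_{v}\varphi+C .
\end{equation*}
Take a new $L>0$ and let $\Theta(s)=\int_{0}^{s}\min\{t,L\}\,dt$. Testing $-\Delta v=a$ with $\min\{v,L\}\varphi$ gives
\begin{equation*}
\int_{\{v<L\}}|\nabla v|^{2}\varphi+\mu_{1}\int\Theta(v)\varphi=\int a\min\{v,L\}\varphi\leq CL .
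\end{equation*}
Therefore $\int D_{v}\varphi\leq\mathcal{N}/L+C_{L}$. We conclude that $\int b\leq C\mathcal{N}/L+C_{L}$, with $C$ independent of $L$. The same bound holds for $\int a$.

By Steps 2 and 3, $\mathcal{M}\leq C\mathcal{M}/L+C_{L}$. Taking $L$ large gives $\mathcal{M}\leq C$.
\end{proof}

The following linear estimate removes the logarithm at the critical order. It fails for general $\Psi\geq0$, for instance when $\Psi$ approaches a Dirac mass at $x_{0}$.

\begin{lem}\label{level}
Let $n\geq3$ and $\Psi=c_{0}+G\nu$, where $c_{0}\geq0$ is a constant and $\nu\geq0$ is bounded. Suppose that $V\in C^{2}(\overline{\Omega})$ vanishes on $\partial\Omega$ and satisfies $-\Delta V\leq\Psi$. Then for all $s\geq0$ and $x_{0}\in\Omega$,
\begin{equation*}
\int\frac{(V-s)^{+}}{|x-x_{0}|^{2}}\,dx\leq C(n,\Omega)\int_{\{V>s\}}\Psi .
\end{equation*}
\end{lem}
\begin{proof}
We may assume $x_{0}=0$ and, by monotone convergence, $s>0$. Let $E=\{V>s\}$, and let $w=(V-s)^{+}$, extended by zero. Kato's inequality gives $-\Delta w\leq\Psi1_{E}$ in $\mathbb{R}^{n}$. Put
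\begin{gather*}
S_{r}=B_{2r}\setminus B_{r},\qquad S_{r}^{*}=B_{4r}\setminus B_{r/2},\\
I(r)=\int_{S_{r}}\frac{w}{|x|^{2}}\,dx,\qquad J(r)=\int_{E\cap S_{r}^{*}}\Psi .
\end{gather*}
We claim that
\begin{equation}\label{three}
I(r)\leq\tfrac12I(2r)+\tfrac14I(r/2)+CJ(r)\qquad\text{for all }r>0 .
\end{equation}
The sum $\sum_{j\in\mathbb{Z}}I(2^{j})$ is finite, and $\sum_{j\in\mathbb{Z}}J(2^{j})=3\int_{E}\Psi$. So the lemma follows by summing \eqref{three} over $r=2^{j}$.

To prove the claim, we distinguish two cases according to the density of $E$. The constant $\theta=\theta(n)>0$ is fixed in the first case.

\emph{Case i)} $|E\cap S_{r}|\leq\theta r^{n}$. Let $h\geq0$ be the Newtonian potential of $\Psi1_{E\cap S_{r}^{*}}$. Then $w-h$ is subharmonic in the interior of $S_{r}^{*}$. For $x\in S_{r}$, the mean value inequality on $B_{r/2}(x)$ gives
\begin{equation*}
w(x)\leq h(x)+Cr^{-n}\int_{S_{r}^{*}}w .
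\end{equation*}
Integrate over $E\cap S_{r}$ and use $\int_{S_{r}}h\leq Cr^{2}J(r)$. We obtain
\begin{equation*}
I(r)\leq CJ(r)+C_{1}\theta\big(I(r/2)+I(r)+I(2r)\big),\qquad C_{1}=C_{1}(n).
\end{equation*}
With $\theta=1/(5C_{1})$, this implies \eqref{three}.

\emph{Case ii)} $|E\cap S_{r}|>\theta r^{n}$. The spherical mean $\bar{w}$ satisfies $-\bar{w}'(t)\leq Ct^{1-n}\int_{\Omega\cap B_{t}}\Psi$ for almost every $t$. Hence
\begin{equation*}
\bar{w}(t)\leq\bar{w}(2t)+Cr^{2-n}\int_{\Omega\cap B_{4r}}\Psi\qquad\text{for }r\leq t\leq2r .
\end{equation*}
Multiplying by $t^{n-3}$ and integrating over $[r,2r]$, we get
\begin{equation*}
I(r)\leq2^{2-n}I(2r)+C\int_{\Omega\cap B_{4r}}\Psi .
\end{equation*}
It remains to bound the last integral by $CJ(r)$.

Since $\partial\Omega$ is smooth and $r\leq\operatorname{diam}\Omega$, there is a $c_{1}=c_{1}(n,\Omega)>0$ such that the set $E'=\{z\in E\cap S_{r}:d(z)\geq c_{1}r\}$ has measure at least $\theta r^{n}/2$. We check that
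\begin{equation}\label{weakH}
\int_{\Omega\cap B_{4r}}G(x,y)\,dx\leq Cr^{n}G(z,y)\qquad\text{for }z\in E',\ y\in\Omega .
\end{equation}
If $|y|\geq8r$, then $|x-y|\geq\frac25|z-y|$ and $d(x)\leq Cd(z)$. So $G(x,y)\leq CG(z,y)$ by \eqref{G2}. If $|y|<8r$, then \eqref{G2} gives
\begin{equation*}
G(z,y)\geq cr^{2-n}\min\Big\{1,\frac{d(y)}{r}\Big\},\qquad G(x,y)\leq\frac{C\min\{|x-y|,d(y)\}}{|x-y|^{n-1}},
\end{equation*}
and \eqref{weakH} follows again.

Integrating \eqref{weakH} against $\nu$ shows that $\int_{\Omega\cap B_{4r}}\Psi\leq Cr^{n}\Psi(z)$ for $z\in E'$. Averaging over $E'$ gives $\int_{\Omega\cap B_{4r}}\Psi\leq CJ(r)$, as required.
\end{proof}

We now bound $u$ independently of $\lambda$. The argument for $v$ is symmetric.

\emph{Case i)} $n<2m+2$. By \eqref{FH}, \eqref{G3} and Lemma \ref{mass},
\begin{equation*}
u=G^{m}F\leq C+G^{m+1}(Pa)\leq C+C\int Pa\leq C .
\end{equation*}

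\emph{Case ii)} $n=2m+2$. We first find a function $\Psi$ of the form required in Lemma \ref{level} such that
\begin{equation}\label{Psi}
a\leq\Psi\qquad\text{and}\qquad\int P\Psi\leq C .
\end{equation}
If $m\geq2$, we take $\Psi=a=G(G^{m-2}H)$, and \eqref{Psi} is part of Lemma \ref{mass}. If $m=1$, we take $\Psi=H_{0}+G(Qb)=a+GD_{u}$. In this case $a=H\geq H_{0}\geq c>0$, so Lemma \ref{mass} gives
\begin{equation*}
\int P\Psi\leq\int Pa+\frac{1}{H_{0}}\int Pa\;GD_{u}\leq C .
\end{equation*}

Next we write
\begin{equation*}
f(v)=f(0)+f'(0)v+\int_{0}^{\infty}f''(s)(v-s)^{+}\,ds .
\end{equation*}
Applying Lemma \ref{level} with $V=v$ at every level $s\geq0$, we obtain
\begin{align*}
\int\frac{F}{|x-x_{0}|^{2}}\,dx&\leq C+C\lambda\Big(f'(0)\int\Psi+\int_{0}^{\infty}f''(s)\int_{\{v>s\}}\Psi\,dx\,ds\Big)\\
&=C+C\int P\Psi\leq C .
\end{align*}
By \eqref{G3}, $G^{m}(x_{0},x)\leq C|x-x_{0}|^{-2}$. Hence $u(x_{0})\leq C$ for every $x_{0}\in\Omega$.

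Letting $\lambda\uparrow\lambda^{*}$, we see that $(u^{*},v^{*})$ is a bounded solution of the integral form of \eqref{PDE} with $\lambda=\lambda^{*}$. It is smooth by elliptic regularity, and Theorem \ref{Thm1} is proved.

\section{Proof of Theorem \ref{Thm2}}

Let $\Omega=B_{1}$ and $n\geq2m+3$. We first prescribe the potentials $P=f'(v)$ and $Q=g'(u)$ as functions of $r=|x|$. We then solve a linear problem for $(u,v)$, and finally read off $f$ and $g$. In this section $c$ and $C$ depend only on $n$ and $m$, and $\varepsilon=\varepsilon(n,m)\in(0,1)$ is small.

\textbf{\emph{Step 1. The potentials.}} For a smooth function $\chi:(0,1]\to[0,1]$, let
\begin{align*}
P(r)&=\sqrt{\varepsilon}\,\exp\Big((2m+2)\int_{r}^{1}\chi(s)\,\frac{ds}{s}\Big),\\
Q(r)&=\sqrt{\varepsilon}\,\exp\Big((2m+2)\int_{r}^{1}(1-\chi(s))\,\frac{ds}{s}\Big).
\end{align*}
Both are nonincreasing and at most $r^{-2m-2}$, and $PQ=\varepsilon r^{-2m-2}$. By monotonicity,
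\begin{equation}\label{PQ}
P(s)Q(\tau)\leq\varepsilon\min\{s,\tau\}^{-2m-2}\qquad\text{for }s,\tau\in(0,1].
\end{equation}

If $\chi=1$ on $[r',r'']$, then $Q$ is constant there, and
\begin{equation*}
\int_{r'}^{r''}P(r)\,r^{2m+1}dr=\frac{\varepsilon}{Q(r'')}\ln\frac{r''}{r'} .
\end{equation*}
Given $\chi$ on $[r'',1]$, this exceeds $1$ once $r'$ is small enough. The same holds for $Q$ on intervals where $\chi=0$. We let $\chi$ equal $1$ and $0$ alternately on a sequence of such intervals tending to the origin. Then
\begin{equation}\label{div}
\int_{0}^{1}P(r)\,r^{2m+1}dr=\int_{0}^{1}Q(r)\,r^{2m+1}dr=\infty .
\end{equation}
In particular $P(r),Q(r)\to\infty$ as $r\to0$.

Since $n>2(m+1)$, the Hardy--Rellich inequality
\begin{equation*}
\big\||x|^{-m-1}h\big\|_{L^{2}(B_{1})}\leq C\|h\|_{W^{m+1,2}(B_{1})}
\end{equation*}
holds. The operator $G^{m}$ maps $L^{2}$ into $W^{2m,2}\subset W^{m+1,2}$. So $T=|x|^{-m-1}G^{m}$ is bounded on $L^{2}(B_{1})$. By \eqref{PQ}, the nonnegative kernel of $P^{1/2}G^{m}Q^{1/2}$ is at most that of $\sqrt{\varepsilon}\,(T+T^{*})$. For small $\varepsilon$ we therefore have
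\begin{equation}\label{strict}
\|P^{1/2}G^{m}Q^{1/2}\|_{L^{2}\to L^{2}}=\|Q^{1/2}G^{m}P^{1/2}\|_{L^{2}\to L^{2}}\leq\tfrac12 .
\end{equation}

\textbf{\emph{Step 2. The linear problem.}} For $r,\tau\in(0,1]$ define
\begin{equation*}
R(r,\tau)=-\partial_{r}\big(G^{m}1_{B_{\tau}}\big)(r)=\frac{1}{|\partial B_{r}|}\int_{B_{r}}G^{m-1}1_{B_{\tau}}>0,
\end{equation*}
and let $(Rp)(r)=\int_{0}^{1}R(r,\tau)p(\tau)\,d\tau$. By \eqref{G3}, $G^{m-1}1_{B_{\tau}}\leq C\tau^{2m-2}$. Moreover, $\int_{B_{r}}G^{m-1}1_{B_{\tau}}$ is symmetric in $r$ and $\tau$. Hence
\begin{equation}\label{R}
R(r,\tau)\leq C\min\big\{r\tau^{2m-2},\ \tau^{n}r^{2m-1-n}\big\}.
\end{equation}
The function $w_{0}=R(\cdot,1)$ satisfies $cr\leq w_{0}(r)\leq Cr$.

Suppose $0\leq w(\tau)\leq\tau^{-5/4}$. By \eqref{PQ} and \eqref{R},
\begin{equation}\label{two1}
\begin{aligned}
P(s)\,R(Qw)(s)&\leq C\varepsilon s^{-2m-1}\int_{s}^{1}\tau^{-\frac54}d\tau+C\varepsilon s^{2m-1-n}\int_{0}^{s}\tau^{n-2m-\frac{13}{4}}d\tau\\
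&\leq C\varepsilon s^{-2m-\frac54}+C\varepsilon s^{-\frac{13}{4}}\leq C\varepsilon s^{-2m-\frac54}.
\end{aligned}
\end{equation}
The second integral converges because $n\geq2m+3$. Next, if $0\leq p(s)\leq s^{-2m-5/4}$, then
\begin{equation}\label{two2}
(Rp)(r)\leq Cr\int_{r}^{1}s^{-\frac{13}{4}}ds+Cr^{2m-1-n}\int_{0}^{r}s^{n-2m-\frac54}ds\leq Cr^{-\frac54}.
\end{equation}

Thus, for small $\varepsilon$, the operator $RPRQ$ has norm at most $\frac12$ for the norm $\sup_{r}r^{5/4}|w(r)|$. By symmetry, so does $RQRP$. Since $Pw_{0},Qw_{0}\leq Cr^{-2m-1}$, the series
\begin{equation*}
w_{1}=\sum_{k\geq0}(RPRQ)^{k}\big(w_{0}+R(Pw_{0})\big),\qquad w_{2}=\sum_{k\geq0}(RQRP)^{k}\big(w_{0}+R(Qw_{0})\big)
\end{equation*}
converge in this norm. All terms are nonnegative, and rearranging them gives
\begin{equation}\label{w}
w_{1}=w_{0}+R(Pw_{2}),\qquad w_{2}=w_{0}+R(Qw_{1}),\qquad cr\leq w_{1},w_{2}\leq Cr^{-\frac54}.
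\end{equation}
By \eqref{two1}, we also have $Pw_{2},Qw_{1}\leq Cr^{-2m-5/4}$.

\textbf{\emph{Step 3. The nonlinearities.}} Define
\begin{equation*}
F(r)=1+\int_{r}^{1}Pw_{2}\,d\tau,\qquad H(r)=1+\int_{r}^{1}Qw_{1}\,d\tau .
\end{equation*}
These functions belong to $L^{1}(B_{1})$. Let $u=G^{m}F$ and $v=G^{m}H$. Since $F=1+\int_{0}^{1}(Pw_{2})(\tau)1_{B_{\tau}}\,d\tau$, and similarly for $H$, \eqref{w} gives
\begin{equation*}
u'=-w_{1}<0,\qquad v'=-w_{2}<0,\qquad u,v\leq Cr^{-1/4}.
\end{equation*}
In particular $F'=Pv'$ and $H'=Qu'$. By bootstrapping, $u,v,F,H$ are smooth on $(0,1]$.

Comparison with the Green operator of $B_{\tau}$ gives $(G^{m}1_{B_{\tau}})(0)\geq c\tau^{2m}$. By \eqref{w} and \eqref{div},
\begin{equation*}
\lim_{r\to0}u(r)\geq c\int_{0}^{1}Pw_{2}\,\tau^{2m}d\tau\geq c\int_{0}^{1}P\,\tau^{2m+1}d\tau=\infty ,
\end{equation*}
and the same is true of $v$. So $u$ and $v$ are diffeomorphisms from $(0,1]$ onto $[0,\infty)$.

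Set $f=F\circ v^{-1}$ and $g=H\circ u^{-1}$. Then
\begin{equation*}
f(0)=g(0)=1,\qquad f'(v(r))=P(r),\qquad g'(u(r))=Q(r).
\end{equation*}
Hence $f'$ and $g'$ are positive, nondecreasing and unbounded, and \eqref{H} holds. Moreover $u=G^{m}f(v)$ and $v=G^{m}g(u)$.

\textbf{\emph{Step 4. The pair $(u,v)$ is extremal.}} Let $u^{\delta},v^{\delta}$ be mollifications of $u,v$ at scale $\delta$. They are smooth on $\overline{B_{1-2\delta}}$. There $(-\Delta)^{k}u^{\delta}\geq0$ and $(-\Delta)^{k}v^{\delta}\geq0$ for $0\leq k<m$, and Jensen's inequality gives
\begin{equation*}
(-\Delta)^{m}u^{\delta}\geq f(v^{\delta}),\qquad(-\Delta)^{m}v^{\delta}\geq g(u^{\delta}).
\end{equation*}
Apply the maximum principle $m$ times and rescale to $B_{1}$. This produces a bounded supersolution for $\lambda=(1-2\delta)^{2m}$. Therefore $\lambda^{*}\geq1$.

For $\lambda<1$ the pair $(u,v)$ is a supersolution. So $(\underline{u},\underline{v})=\lim_{\lambda\uparrow1}(u_{\lambda},v_{\lambda})$ lies below $(u,v)$ and solves the integral system with $\lambda=1$. Put $y=u-\underline{u}$ and $z=v-\underline{v}$. By convexity,
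\begin{equation*}
0\leq y\leq G^{m}(Pz),\qquad 0\leq z\leq G^{m}(Qy).
\end{equation*}
Also $Qy^{2}+Pz^{2}\leq C|x|^{-2m-5/2}$, which is integrable on $B_{1}$. From \eqref{strict} we get
\begin{equation*}
\|Q^{1/2}y\|_{L^{2}}\leq\tfrac12\|P^{1/2}z\|_{L^{2}}\leq\tfrac14\|Q^{1/2}y\|_{L^{2}}<\infty ,
\end{equation*}
so $y=z=0$.

A bounded solution for some $\lambda\geq1$ would lie above $(\underline{u},\underline{v})=(u,v)$, which is impossible. Thus $\lambda^{*}=1$ and $(u^{*},v^{*})=(u,v)$. Both components are unbounded, and Theorem \ref{Thm2} is proved.

\section{Proof of Theorem \ref{Thm3}}

Let $\lambda^{*}/2\leq\lambda<\lambda^{*}$, and let $u=(u_{1},\dots,u_{N})$ be the minimal solution of \eqref{GPDE}. Put $F_{i}=\lambda f_{i}(u)$ and $A_{ij}=\lambda\partial_{j}f_{i}(u)\geq0$. Constants again do not depend on $\lambda$. Testing the equations with $\varphi$ and summing, we find $\sum_{i}\int F_{i}\varphi\leq C$, as in \eqref{L1}. By \eqref{G1}, this implies $\|u_{i}\|_{L^{1}(\Omega)}\leq C$.

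\subsection{Boundary layer estimates}

\begin{lem}\label{layer}
There is a $\delta=\delta(\Omega)>0$ such that $|u|\leq C$ on $\{d<3\delta\}$.
\end{lem}
\begin{proof}
For a unit vector $e$ and $h>0$, consider the cap
\begin{equation*}
\Sigma=\Big\{x\in\Omega:\ x\cdot e<h+\min_{y\in\overline{\Omega}}y\cdot e\Big\}.
\end{equation*}
Let $x'$ be the reflection of $x$ in the hyperplane bounding $\Sigma$. By compactness, the inner normal on $\overline{\Sigma}\cap\partial\Omega$ tends to $e$ as $h\to0$, uniformly in $e$. So there is an $h_{0}(\Omega)>0$ such that every cap with $h\leq h_{0}$ is reflected into $\Omega$.

Fix such a cap. Suppose a nonnegative function $w$ satisfies $w(x)\leq w(x')$ on $\Sigma$. By the maximum principle in $\Sigma$, so does $Gw$. This property is also preserved by composition with the nondecreasing functions $f_{i}$. Hence it holds for each iterate that defines the minimal solution, and so for each $u_{i}$. Varying $h$, we conclude that $\partial_{e}u_{i}\geq0$ in the cap of height $h_{0}$.

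Now let $\eta>0$ be small, let $d(x)<\eta$, and let $e_{0}$ be the inner normal at the boundary point nearest to $x$. Suppose $|e-e_{0}|<\eta$ and $0<t<\eta$. Since $\Omega$ is convex, $x+te$ lies in the cap with direction $e$ and height $(2+\operatorname{diam}\Omega)\eta\leq h_{0}$. Thus $u_{i}\geq u_{i}(x)$ on a truncated cone of fixed volume. This gives $u_{i}(x)\leq C\|u_{i}\|_{L^{1}(\Omega)}\leq C$, and we take $\delta=\eta/3$.
\end{proof}

We may assume that $\Omega'=\{d>\delta\}$ is smooth. By Lemma \ref{layer} and interior elliptic estimates, each derivative of $u$ is bounded on $\partial\Omega'$ independently of $\lambda$.

\subsection{Interior estimates}

\begin{lem}\label{super}
There exist $\nu_{i}\geq0$ such that the functions $\phi_{i}=G^{m_{i}}\nu_{i}$ satisfy
\begin{equation*}
\sum_{j}A_{ij}\phi_{j}\leq\nu_{i},\qquad\int_{\Omega'}\nu_{i}\leq C,\qquad(-\Delta)^{k}\phi_{i}\geq c>0\ \text{ on }\overline{\Omega'}\quad(0\leq k<m_{i}).
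\end{equation*}
\end{lem}
\begin{proof}
The operator $(\mathcal{T}\phi)_{i}=G^{m_{i}}(\sum_{j}A_{ij}\phi_{j})$ is compact and positive on $C(\overline{\Omega})^{N}$. It maps $(\varphi,\dots,\varphi)$ above a positive multiple of itself, so its spectral radius $\kappa$ is positive. The Krein--Rutman theorem gives a nonnegative eigenfunction $\phi$ for $\kappa$. Since $A_{i,i+1}>0$, every $\phi_{i}$ is comparable to $\varphi$.

If $\kappa>1$, then for small $t>0$ we have $u-t\phi\geq0$ and
\begin{equation*}
\lambda G^{m_{i}}f_{i}(u-t\phi)=u_{i}-t\kappa\phi_{i}+o(t)\varphi\leq u_{i}-t\phi_{i}.
\end{equation*}
This contradicts the minimality of $u$. So $\kappa\leq1$, and $\nu_{i}=\kappa^{-1}\sum_{j}A_{ij}\phi_{j}$ satisfies the first inequality.

Let $\gamma_{i}=\int\nu_{i}\varphi$, and normalize $\phi$ so that $\max_{i}\gamma_{i}=1$. This gives the second inequality. By \eqref{G1}, $G^{k}\nu_{i}\geq c\gamma_{i}\varphi$ for $1\leq k\leq m_{i}$. By Lemma \ref{layer}, $A_{i,i+1}\geq c$ on $\{d<3\delta\}$. Hence
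\begin{equation*}
\gamma_{i}\geq\int A_{i,i+1}\phi_{i+1}\varphi\geq c\gamma_{i+1}.
\end{equation*}
Going around the cycle, we get $\gamma_{i}\geq c$ for all $i$. The third inequality follows.
\end{proof}

We use $\phi$ as a barrier. Suppose $w=(w_{1},\dots,w_{N})$ is smooth on $\overline{\Omega'}$ and satisfies
\begin{equation}\label{sub}
(-\Delta)^{m_{i}}w_{i}\leq\sum_{j}A_{ij}w_{j}\ \text{ in }\Omega',\qquad(-\Delta)^{k}w_{i}\leq C\ \text{ on }\partial\Omega'\quad(0\leq k<m_{i}).
\end{equation}
We claim that $w_{i}\leq M\phi_{i}$ in $\Omega'$, with $M$ independent of $\lambda$.

By Lemma \ref{super}, we can choose such an $M$ so that $z=w-M\phi$ satisfies $(-\Delta)^{k}z_{i}\leq0$ on $\partial\Omega'$ for $0\leq k<m_{i}$. Suppose that $t=\max_{j}\max_{\overline{\Omega'}}z_{j}/\phi_{j}$ is positive. Then $(-\Delta)^{m_{i}}z_{i}\leq\sum_{j}A_{ij}z_{j}\leq t\nu_{i}$. If $G_{\Omega'}$ is the Green operator of $\Omega'$, the maximum principle gives
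\begin{equation*}
z_{i}\leq t\,G_{\Omega'}^{m_{i}}\nu_{i}<t\phi_{i}\qquad\text{on }\overline{\Omega'}.
\end{equation*}
This contradicts the definition of $t$ and proves the claim.

Fix a cut-off function $\zeta\in C_{c}^{\infty}(\Omega')$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $\{d\geq2\delta\}$. By Lemma \ref{layer}, $u_{i}\leq C+G^{m_{i}}(\zeta F_{i})$.

\emph{Case i)} $n\leq2m_{i}+1$. For every unit vector $e$, the function $w=\partial_{e}u$ satisfies \eqref{sub}. Hence $|\nabla u_{j}|\leq M\phi_{j}$ for all $j$, and $|\nabla F_{i}|\leq M\nu_{i}$ in $\Omega'$. So $F_{i}$ is bounded in $W^{1,1}(\Omega')$; this part does not use the restriction on $n$. By \eqref{G3} and Hardy's inequality in $L^{1}$,
\begin{equation*}
G^{m_{i}}(\zeta F_{i})(x_{0})\leq C\int\frac{\zeta F_{i}}{|x-x_{0}|}\,dx\leq C\int|\nabla(\zeta F_{i})|\leq C .
\end{equation*}

\emph{Case ii)} $n=2m_{i}+2$ and $f_{1},\dots,f_{N}$ are convex. For every $l$, convexity shows that the matrix
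\begin{equation*}
Y_{l}=D^{2}F_{l}-\sum_{j}A_{lj}D^{2}u_{j}
\end{equation*}
is positive semidefinite. So $w=-\partial_{ee}u$ satisfies \eqref{sub} for every unit vector $e$. Hence the eigenvalues of $D^{2}u_{j}$ are at least $-M\phi_{j}$ in $\Omega'$. Their sum is nonpositive, because $u_{j}$ is superharmonic. Therefore $|D^{2}u_{j}|\leq C\phi_{j}$, and $\sum_{j}A_{ij}|D^{2}u_{j}|\leq C\nu_{i}$ in $\Omega'$.

By the divergence theorem,
\begin{equation*}
\int_{\Omega'}|Y_{i}|\leq\int_{\Omega'}\operatorname{tr}Y_{i}\leq\int_{\partial\Omega'}|\nabla F_{i}|+C\int_{\Omega'}\nu_{i}\leq C .
\end{equation*}
Thus $F_{i}$ is bounded in $W^{2,1}(\Omega')$. Using \eqref{G3}, and Hardy's inequality twice, we arrive at
\begin{equation*}
G^{m_{i}}(\zeta F_{i})(x_{0})\leq C\int\frac{\zeta F_{i}}{|x-x_{0}|^{2}}\,dx\leq C\int|D^{2}(\zeta F_{i})|\leq C .
\end{equation*}

In both cases $u_{i}\leq C$ independently of $\lambda$. Letting $\lambda\uparrow\lambda^{*}$ proves Theorem \ref{Thm3}.

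\end{document}
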